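\documentclass[10pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{definition}[theorem]{Definition}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathcal{E}}
\newcommand{\Q}{\mathcal{Q}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\PP}{\mathcal{P}}
\newcommand{\eps}{\varepsilon}
\newcommand{\loc}{\mathrm{loc}}

\begin{document}

\title{Locally bounded finite energy solutions to the isentropic and isothermal Euler equations in general geometry}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We construct global entropy solutions of the compressible Euler equations in a nozzle or in spherical symmetry, for data of finite mass and energy and for every adiabatic exponent $\gamma\ge1$. In the isothermal case $\gamma=1$ we assume a moment condition that bounds the energy from below. The cross section may be any positive, locally Lipschitz function that is integrable near the finite ends of the domain. The solutions satisfy the local energy inequality for positive times, across the origin in the spherical case. They also become locally bounded, instantly, at every point that has gas on both sides. The main tool is a bound of order $1/t$ on the Riemann invariants, which depends on the solution only through its mass and energy. It reduces the existence problem to the compactness theory for bounded solutions.
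\end{abstract}

\section{Introduction}

We study the Cauchy problem for a polytropic gas in a duct of cross section $A(x)$. For $t\ge0$ and $x\in\Omega$, the density $\rho\ge0$ and the velocity $u$ satisfy
\begin{equation}\label{euler}
\begin{aligned}
&\partial_t(\rho A)+\partial_x(\rho uA)=0,\\
&\partial_t(\rho uA)+\partial_x(\rho u^2A)+A\,\partial_xP(\rho)=0,
\end{aligned}
\qquad P(\rho)=\frac{\rho^\gamma}{\gamma},\quad\gamma\ge1 .
\end{equation}
Any other positive constant in the pressure can be removed by scaling. About the geometry we assume only that
\begin{equation}\label{geom}
\begin{gathered}
\text{$\Omega$ is an open interval, $A>0$ is locally Lipschitz in $\Omega$,}\\
\text{and $A$ is integrable near each finite endpoint of $\Omega$.}
\end{gathered}
\end{equation}
This covers all locally Lipschitz nozzles on $\Omega=\R$, whatever their behavior at infinity. It also covers spherical symmetry in $\R^d$, where $\Omega=(0,\infty)$ and $A=x^{d-1}$.

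Put $m:=\rho u$, $a:=A'/A$ and $\theta:=(\gamma-1)/2$. The sound speed is $c:=\rho^\theta$. Let
\[
U(\rho):=\frac{\rho^\gamma}{\gamma(\gamma-1)},\quad g(\rho):=\frac{\rho^\theta}{\theta}\quad(\gamma>1),
\qquad
U(\rho):=\rho\log\rho,\quad g(\rho):=\log\rho\quad(\gamma=1).
\]
The Riemann invariants, the energy density and the energy flux are
\[
w:=u+g,\qquad z:=u-g,\qquad \E:=\tfrac12\rho u^2+U,\qquad \Q:=(\E+P)u .
\]
Inequalities for $w$ and $z$ are always meant on the set $\{\rho>0\}$. We consider initial data $(\bar\rho,\bar u)$ with
\begin{equation}\label{data}
0<\bar M:=\int_\Omega\bar\rho A\,dx<\infty,\qquad
\int_\Omega\big(\bar\rho\bar u^2+|U(\bar\rho)|\big)A\,dx<\infty,
\end{equation}
and we write $\bar E:=\int_\Omega\E(\bar\rho,\bar u)A\,dx$. If $\gamma=1$, then $U$ changes sign. To keep the energy bounded below we then also require that
\begin{equation}\label{moment}
\int_\Omega\big(e^{-V}+\bar\rho V\big)A\,dx<\infty\quad\text{for some Lipschitz function $V\ge0$.}
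\end{equation}
If $A$ grows at most polynomially, for instance in spherical symmetry, it suffices that $\int_\Omega\bar\rho\log(1+|x|)A\,dx<\infty$.

For $\gamma>1$ let $\mu$ be the probability measure on $(-1,1)$ with density proportional to $(1-\tau^2)^\lambda$, where $\lambda:=(3-\gamma)/(2(\gamma-1))$. A weight $\psi$ generates the entropy pair
\begin{equation}\label{pairs}
(\eta_\psi,q_\psi):=\rho\int(1,\,u+c\tau)\,\psi(u+g\tau)\,\mu(d\tau),
\end{equation}
and $\psi(s)=s^2/2$ gives $(\E,\Q)$. The entropy inequality for a pair $(\eta,q)$ is
\begin{equation}\label{entropy}
\partial_t(\eta A)+\partial_x(qA)+(\rho u\,\eta_{,\rho}-q)A'\le0,
\end{equation}
where $\eta_{,\rho}$ is taken at fixed $u$, and all terms are set to zero in the vacuum. For $(\E,\Q)$ and any $\gamma\ge1$ it is the \emph{local energy inequality}
\begin{equation}\label{lei}
\partial_t(\E A)+\partial_x(\Q A)\le0 .
\end{equation}

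\begin{definition}\label{def}
A pair $(\rho,u)$ on $[0,\infty)\times\Omega$ is an admissible finite energy solution with data $(\bar\rho,\bar u)$ if the following hold.
\begin{enumerate}
\item For a.e.\ $t$ we have $\int_\Omega\rho A\,dx=\bar M$ and $\int_\Omega\E A\,dx\le\bar E$. The integral $\int_\Omega(\rho u^2+|U|)A\,dx$ is bounded on bounded time intervals.
\item The equations \eqref{euler} and the initial condition hold in the sense of distributions on $[0,\infty)\times\Omega$.
\item In $(0,\infty)\times\Omega$ the flux $\Q$ is locally integrable and \eqref{lei} holds. If $\gamma>1$, then \eqref{entropy} holds there for every convex $\psi\in C^2(\R)$ of at most quadratic growth.
\item As $t\to0$ outside a null set, $\rho$, $m$ and $\E$ converge to their initial values in $L^1_\loc(\Omega)$.
\end{enumerate}
\end{definition}

The mass to the left of a point is $h(t,x):=\int_{\Omega\cap(-\infty,x)}\rho A\,dy$. This function has a continuous representative, so the set
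\[
\OO:=\{t>0,\ 0<h<\bar M\}
\]
of points with gas on both sides is open. Outside $\OO$ we have $\rho=0$ a.e.

\begin{theorem}[Global existence and local boundedness]\label{main}
Let $\gamma\ge1$. Assume \eqref{geom} and \eqref{data}, and also \eqref{moment} if $\gamma=1$. Then there exists an admissible finite energy solution with the following properties.
\begin{enumerate}
\item[(i)] For all $T,\delta>0$ and compact $K\subset\Omega$ there is a constant $C$ such that, a.e.\ in $(0,T)\times K$,
\begin{equation}\label{bounds}
w\le\frac Ct\quad\text{where }h\ge\delta,\qquad z\ge-\frac Ct\quad\text{where }h\le\bar M-\delta .
\end{equation}
In particular, $\rho$ and $m$ belong to $L^\infty_\loc(\OO)$.
\item[(ii)] Let $\Omega=(0,\infty)$ and $A=x^\alpha$ with $\alpha>0$. Then $\Q A\in L^1_\loc((0,\infty)\times[0,\infty))$, and \eqref{lei} holds for test functions that need not vanish at $x=0$. If $\alpha=d-1$, the associated radial flow is a weak solution of the Euler equations in $[0,\infty)\times\R^d$, and it satisfies the local energy inequality in $(0,\infty)\times\R^d$.
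\end{enumerate}
\end{theorem}

Finite energy solutions were introduced by LeFloch and Westdickenberg \cite{LW}. They treated $1<\gamma\le5/3$, in spherical symmetry or in nozzles with $A$ bounded above and below and $(A')_-\in L^1\cap L^\infty$. Their entropy inequalities are restricted to subquadratic weights, and they left \eqref{lei} open. Chen and Perepelitsa \cite{CP1,CP2} developed the compactness framework further, and Chen and Schrecker \cite{CS} reached all $\gamma>1$. The nozzle theorem of \cite{CS} requires $A\in C^2$, $A'/A\in L^\infty(\R)$ and integrability of $A'$ on a half-line, and it again concerns subquadratic weights. Schrecker \cite{S} and Chen and Wang \cite{CW} obtained the full weak formulation at the origin for $\gamma>1$.

For $\gamma=1$ the representation \eqref{pairs} is not available. The existence results known to us concern data of bounded variation \cite{N,MMU} or bounded data \cite{HW,LS,CHY}. They do not cover general large spherical flows that include the origin.

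To our knowledge, Theorem~\ref{main} is new in four respects. It includes isothermal flow. It needs no global condition on $A'$. It gives \eqref{lei} without extra integrability of the data. Finally, it shows that unbounded data are regularized to $L^\infty_\loc(\OO)$. The origin does not belong to $\OO$, and singularities with unbounded density are known to form there \cite{MRRS}.

The theorem has some limits. We do not prove that $\Q$ is integrable down to $t=0$, so the entropy inequalities are stated for $t>0$ and are complemented by the strong initial trace. The bounds \eqref{bounds} are proved for the solutions we construct, not for all entropy solutions. We keep the finite mass setting of \cite{LW}, whereas \cite{CS,S,CW} allow infinite mass.

The idea behind \eqref{bounds} is as follows. A forward characteristic on which $w$ is large must move fast or cross gas of high specific energy. Only a finite amount of energy can cross it, so it passes through little mass. It therefore stays in a bounded region, which it can do only for a short time. In Section~\ref{sec2} we turn this into a barrier built from primitives of the mass and the energy. Such primitives were used to modify the Riemann invariants by Tsuge \cite{T1,T2} and by Lu, Sawada and Tsuge \cite{LST}, for bounded data in planar flow. Our barrier is localized and blows up at $t=0$, so the resulting bound does not depend on the supremum of the data. We compare solutions with it by means of exponential entropies, which go back to Lax \cite{L}. In Section~\ref{sec3} we pass to the limit, using only the compactness theorems for bounded solutions.

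We write $b_\pm:=\max\{\pm b,0\}$. The \emph{mirror image} of a statement is obtained from $(x,u)\mapsto(-x,-u)$, which exchanges $w$ and $-z$.

\section{Bounded solutions in a closed nozzle}\label{sec2}

\subsection{Entropies and compactness}

The sets
\[
\Sigma_B:=\{(\rho,m):\rho>0,\ |u|+g(\rho)\le B\}\cup\{(0,0)\}
\]
are compact and convex. For $k\in\R$ we define exponential entropies. If $\gamma>1$, let $\eta_k:=\eta_\psi$ with $\psi(s)=e^{ks}$, and let $\xi_k:=\int\tau e^{kg\tau}d\mu\big/\int e^{kg\tau}d\mu$. If $\gamma=1$, let
\[
\eta_k:=\rho^{\nu_k}e^{ku},\qquad \xi_k:=k/\nu_k,\qquad \nu_k:=\tfrac12+\sqrt{\tfrac14+k^2},
\]
so that $\nu_k(\nu_k-1)=k^2$ and $\frac12<\nu_k-|k|\le1$. In both cases the flux $q_k$ and the source term satisfy
\begin{equation}\label{exp1}
q_k=(u+c\xi_k)\eta_k,\qquad \rho u\,\eta_{k,\rho}-q_k=c\xi_k(ku-1)\eta_k .
\end{equation}
For $k>0$ we have
\begin{equation}\label{exp2}
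0\le\xi_k\le1,\qquad \eta_k\le(\rho+\sqrt\rho)\,e^{kw}.
\end{equation}
As $k\to\infty$, we have $k^{-1}\log\eta_k\to w$ wherever $\rho>0$, and $c(1-\xi_k)\to0$ uniformly for bounded $\rho$. For $\gamma>1$ the last fact holds because $\xi_k$ depends only on $kg$ and tends to $1$ as $kg\to\infty$.

Let $\PP$ be the following family of entropy pairs. If $\gamma>1$, it consists of the pairs \eqref{pairs} with convex $\psi\in C^2$. If $\gamma=1$, it consists of $\pm(\rho,m)$, $\pm(m,\rho u^2+P)$, $(\E,\Q)$ and all $(\eta_k,q_k)$. All these entropies are convex in $(\rho,m)$; see \cite{LPT} for $\gamma>1$ and \eqref{hess} below for $\gamma=1$. The functions $\eta$, $q$ and $\rho u\,\eta_{,\rho}$ are continuous on each $\Sigma_B$.

We rely on the following theorem. For $\gamma>1$ it is due to DiPerna \cite{D}, Ding, Chen and Luo \cite{DCL}, Lions, Perthame and Tadmor \cite{LPT}, and Lions, Perthame and Souganidis \cite{LPS}. For $\gamma=1$ it is due to Huang and Wang \cite{HW}, whose parameter $\xi\in(-1,1)$ is our $\xi_k$.

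\begin{theorem}[Compactness of bounded sequences]\label{cc}
Let $v^n=(\rho^n,m^n)$ be $\Sigma_B$-valued functions on an open set of $\R^2$. Suppose that $\partial_t\eta(v^n)+\partial_xq(v^n)$ is precompact in $H^{-1}_\loc$ for all pairs \eqref{pairs} with $\psi\in C^2$ if $\gamma>1$, and for all pairs $(\eta_k,q_k)$ if $\gamma=1$. Then a subsequence of $v^n$ converges a.e.
\end{theorem}

Every $C^2$ weight is a difference of convex ones, so for $\gamma>1$ it is enough to consider $\PP$. The hypothesis holds for a given pair as soon as
\begin{equation}\label{murat}
\partial_t\eta(v^n)+\partial_xq(v^n)\le C+\partial_xr^n\quad\text{with $r^n\to0$ in $L^2_\loc$.}
\end{equation}
Indeed, the difference of the two sides is nonnegative and bounded in $H^{-1}_\loc$, hence locally bounded as a measure. The left side is bounded in $W^{-1,\infty}_\loc$, so Murat's lemma \cite{M} applies.

For the rest of this section $J=(\ell,r)$ is a bounded interval, and $A$ is positive and Lipschitz on $\bar J$. We place walls at $\ell$ and $r$ by reflection: $A$ and $\rho$ are extended evenly, and $u$ oddly, across both endpoints. All functions are then periodic on $\R$.

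\begin{definition}
A bounded solution in $J$ on $[0,T]$ is a weakly continuous map $t\mapsto(\rho,m)(t,\cdot)$ with these symmetries and with values in some $\Sigma_B$, such that
\begin{equation}\label{weak}
\iint\big(\eta\phi_t+q\phi_x-a(\rho u\,\eta_{,\rho}-q)\phi\big)A\,dx\,dt+\int(\eta\phi)|_{t=0}\,A\,dx\ge0
\end{equation}
for all $(\eta,q)\in\PP$ and all Lipschitz $\phi\ge0$ with compact support in $[0,T)\times\R$.
\end{definition}

By weak continuity and convexity, \eqref{weak} extends to test functions that do not vanish at $t=T$, with $\int(\eta\phi)|_{t=T}A\,dx$ on the right. Hence bounded solutions can be concatenated in time. By symmetry, the mass equation and \eqref{lei} hold on $J$ for test functions that need not vanish at the walls. In particular, the mass $M$ in $J$ is constant, and the energy in $J$ never exceeds its initial value.

Let $E_*$ be an upper bound for $\int_J|\E|A\,dx$ on $[0,T]$, and define
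\[
h(t,x):=\int_\ell^x\rho A\,dy,\qquad e(t,x):=-\int_x^r\E A\,dy .
\]
Then $h$ is Lipschitz and $|e|\le E_*$. Let $\phi\ge0$ be a test function on $(0,T)\times J$. Testing \eqref{lei} with $\int_\ell^x\phi\,dy$, and using the mass equation, we get
\begin{equation}\label{pot}
h_t=-mA,\quad h_x=\rho A,\qquad e_t\ge-\Q A,\quad e_x=\E A .
\end{equation}
Testing \eqref{lei} with $\int_x^r\phi\,dy$ gives
\begin{equation}\label{flux}
\iint\phi\,\Q A\,dx\,dt\le E_*\iint|\phi_t|\,dx\,dt .
\end{equation}

\subsection{A comparison principle}

A smooth solution satisfies $w_t+(u+c)w_x+acu=0$. The next lemma shows that a bounded entropy solution stays below strict supersolutions of this equation.

\begin{lemma}\label{comp}
Consider a bounded solution in $J$ on $[0,T]$. Let $x_0\in[\ell,r)$ and $D:=(0,T)\times(x_0,r)$. Suppose that $W,W_x,F\in L^\infty(D)$ and that $W_t\ge F$ in the sense of distributions. Assume that, up to a null set, $S:=\{\rho>0,\ w\ge W\}$ has positive distance from $\{t=0\}$ and from $\{x=x_0\}$. Assume also that, for some $\sigma>0$,
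\begin{equation}\label{super}
F+(u+c)W_x+acu\ge\sigma(1+|u|)\quad\text{a.e.\ in }S .
\end{equation}
Then $w\le W$ a.e.\ in $D$.
\end{lemma}

\begin{proof}
We may assume $M>0$. Fix $T'<T$ and $0<M'<M$. Choose a smooth $\phi_0\ge0$ that equals $1$ near $S$ and vanishes near $\{t=0\}\cup\{x=x_0\}$. Put
\[
\phi:=(T'-t)_+\,(M'-h)_+\,\phi_0 .
\]
This function is Lipschitz and has compact support in $D$. For $k\ge1$ let $\lambda_k:=u+c\xi_k$. Since $h_t+\lambda_kh_x=\rho Ac\xi_k\ge0$, we have $\phi_t+\lambda_k\phi_x\le0$ in $S$.

Use \eqref{weak} for $(\eta_k,q_k)$ with the test function $\phi e^{-k\widetilde W}$, where $\widetilde W$ is a mollification of $W$. Bound $\widetilde W_t$ from below by the mollification of $F$, and then remove the mollification by dominated convergence. In view of \eqref{exp1} we obtain
\begin{equation}\label{comp1}
\iint A\eta_ke^{-kW}\big(k\phi R_k-\phi_t-\lambda_k\phi_x\big)\,dx\,dt\le0,
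\end{equation}
where $R_k:=F+\lambda_kW_x+ac\xi_k(u-1/k)$. The difference between $R_k$ and the left side of \eqref{super} is
\[
-c(1-\xi_k)(W_x+au)-ac\xi_k/k .
\]
Hence $R_k\ge\sigma/2$ in $S$ for all large $k$.

Outside $S$, \eqref{exp2} shows that the integrand of \eqref{comp1} is bounded in absolute value by $Ck(\rho+\sqrt\rho)(1+|u|)$. This is at most $Ck$ on $\Sigma_B$, also when $\gamma=1$. Therefore
\[
\iint_S\phi A\,\eta_ke^{-kW}\,dx\,dt\le C\quad\text{for all large $k$.}
\]
Where $\rho>0$ and $w>W$, we have $\eta_ke^{-kW}\to\infty$. By Fatou's lemma, $w\le W$ a.e.\ in $\{t<T',\ h<M'\}$. Now let $T'\to T$ and $M'\to M$, and note that $\rho=0$ a.e.\ in $\{h=M\}$.
\end{proof}

\subsection{Pointwise bounds from mass and energy}

The rate at which energy crosses a forward characteristic, per unit area, is
\[
G:=(u+c)\E-\Q=c\E-Pu .
\]

\begin{lemma}\label{alg}
There are constants $w_0\ge1$ and $C_0>0$, depending only on $\gamma$, such that $w\ge w_0$ implies $G\ge0$ and
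\begin{equation}\label{alg1}
w\big(1+\rho c+(u+c)_-\big)+(1+c)(1+|u|)\le6(u+c)+C_0G .
\end{equation}
\end{lemma}

\begin{proof}
Let $\gamma>1$ and $w_0:=2+2/\theta$. We have
\[
G=\rho c\Big(\frac{u^2}2-\frac{uc}\gamma+\frac{c^2}{\gamma(\gamma-1)}\Big),
\]
and the quadratic form is positive definite. Since $w\le w^2\le C(u^2+c^2)$, we get $w\rho c\le CG$. If $\rho\le1$, then $c\le1$ and $u\ge w/2\ge1$, so the remaining terms on the left of \eqref{alg1} are at most $6u$. If $\rho\ge1$, then $c\ge1$. The remaining terms, and also $|u+c|$, are then at most $C(u^2+c^2)\le CG$.

Let $\gamma=1$ and $w_0:=4$. Then
\[
G=\rho\big(w-2+\tfrac12(u-2)^2\big)\ge\tfrac12\rho\big(w+(u-2)^2\big),
\]
so $w\rho\le2G$. If $\rho\le1$, then $u\ge w$, and the remaining terms are at most $6u$. If $\rho\ge1$, then $w+1+|u|\le CG$. Moreover, $(u+1)_-\ne0$ forces $w\le\log\rho\le\rho$, and thus $w(u+1)_-\le\rho|u|\le CG$.
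\end{proof}

The next estimate is the core of the paper.

\begin{proposition}[One-sided bound]\label{key}
Consider a bounded solution in $J$ on $[0,T]$. Let $\ell\le x_0<x_1<x_2\le r$ and $\delta>0$, and assume that $h(t,x_0)\le\delta$ for all $t\in[0,T]$. Then
\[
w\le C/t\quad\text{a.e.\ in }\{x\le x_1,\ h\ge2\delta\}.
\]
The constant depends only on $\gamma$, $\delta$, $x_0,x_1,x_2$, and on upper bounds for $T$, for $E_*$, and for $A$, $1/A$, $|a|$ on $[x_0,x_2]$. It is independent of the supremum of the solution.
\end{proposition}

\begin{proof}
\textbf{Step 1.} We construct the barrier. Let $\beta$ be smooth and nondecreasing, with $\beta=0$ on $(-\infty,\delta]$ and $\beta=1$ on $[2\delta,\infty)$. Let $\omega$ be smooth and nonincreasing, with $\omega=1$ on $(-\infty,x_1]$ and $\omega=0$ on $[x_2,\infty)$. Put $\zeta:=t\,\beta(h)\,\omega(x)$. Since $h_t+(u+c)h_x=\rho cA$, we have
\begin{equation}\label{zeta}
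\zeta_t+(u+c)\zeta_x\le C_1\big(1+\rho c+(u+c)_-\big)\quad\text{for }x\in(x_0,x_2).
\end{equation}
Taking the extrema over $[x_0,x_2]$, define
\[
\Lambda:=C_1+(T+1)(1+\sup|a|),\qquad \Lambda':=C_0\Lambda/\min A .
\]
On $D=(0,T)\times(x_0,r)$, and for $0<\eps<1$, let
\[
\Xi:=w_0(T+1)+6\Lambda(x-x_0)+\Lambda'(e+E_*),\qquad W:=\frac{\Xi}{\zeta+\eps}.
\]
Then $W\ge w_0$. By \eqref{pot}, we have $W_x\in L^\infty(D)$ and
\[
W_t\ge F:=-\frac{\Lambda'\Q A+W\zeta_t}{\zeta+\eps}\in L^\infty(D).
\]

\textbf{Step 2.} We check the hypotheses of Lemma~\ref{comp}. Suppose that the solution takes values in $\Sigma_B$, with $B\ge1$, and let $\eps<1/(2B)$. In $S=\{\rho>0,\ w\ge W\}$ we have $B\ge W\ge1/(\zeta+\eps)$, hence $\zeta\ge1/(2B)$. The function $\zeta$ is Lipschitz, and it vanishes for $t=0$, for $x=x_0$ and for $x\ge x_2$. So $S$ lies in $\{x<x_2\}$, at positive distance from $\{t=0\}$ and $\{x=x_0\}$.

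In $S$ we have $w_0\le W\le w$. By \eqref{zeta} and Lemma~\ref{alg},
\begin{align*}
(\zeta+\eps)\big(F+(u+c)W_x\big)
&=6\Lambda(u+c)+\Lambda'AG-W\big(\zeta_t+(u+c)\zeta_x\big)\\
&\ge\Lambda\big(6(u+c)+C_0G\big)-C_1w\big(1+\rho c+(u+c)_-\big)\\
&\ge\Lambda(1+c)(1+|u|).
\end{align*}
Since $\zeta+\eps\le T+1$, this gives \eqref{super} with $\sigma=1$. Hence $w\le W$. On $\{x\le x_1,\ h\ge2\delta\}$ we have $x>x_0$ and $\zeta=t$, so $w\le\Xi/t$ there. The bound for $\Xi$ on this set involves only the quantities listed.
\end{proof}

\subsection{Existence of bounded solutions}

\begin{proposition}\label{exist}
For all initial data on $J$ with values in some $\Sigma_B$, there is a global solution in $J$ that is a bounded solution on every $[0,T]$.
\end{proposition}

\begin{proof}
\textbf{Step 1.} We rewrite the system. Let $v:=(\rho,m)$ if $\gamma>1$, and $v:=A\,(\rho,m)$ if $\gamma=1$. With $f(\rho,m):=(m,m^2/\rho+P(\rho))$, the equations become
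\[
v_t+f(v)_x=a\,s(v),\qquad s(v):=-uv\ \ (\gamma>1),\qquad s(v):=(0,v_1)\ \ (\gamma=1).
\]
The inequalities \eqref{weak} are equivalent to
\begin{equation}\label{ventropy}
\eta(v)_t+q(v)_x\le a\,\nabla\eta(v)\cdot s(v)\quad\text{for all }(\eta,q)\in\PP,
\end{equation}
with the initial term included. For $\gamma=1$ this follows from the mass equation and the identities $\eta_k(v)=A^{\nu_k}\eta_k(\rho,m)$ and $\E(v)=A\E(\rho,m)+\rho A\log A$. In Steps 2 and 3 we write $\rho$ for the first component of $v$. Put $v_*:=(1,0)$, and enlarge $B\ge1$ so that $v_*$ and $v(0,\cdot)$ lie in $\Sigma_B$.

\textbf{Step 2.} Let $\varphi_\eps$ be an even mollifier and $a^\eps:=a\star\varphi_\eps$. Consider the periodic problem
\begin{equation}\label{visc}
v_t+f(v)_x=a^\eps s(v)+\eps v_{xx}+\eps(v_*-v)
\end{equation}
with initial value $(1-\eps)\,v(0,\cdot)\star\varphi_\eps+\eps v_*\in\Sigma_B$. It has a unique smooth solution as long as $v$ is bounded and $\rho$ is bounded away from zero. By uniqueness, this solution has the required symmetries. It satisfies
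\[
w_t+\Big(u+c-2\eps\frac{\rho_x}\rho\Big)w_x-\eps w_{xx}
=-\eps(\theta+1)\rho^{\theta-2}\rho_x^2+\nabla w\cdot\big(a^\eps s+\eps(v_*-v)\big),
\]
and $-z$ satisfies the mirror image of this equation. The sublevel sets of $w$ are convex, so $\nabla w\cdot(v_*-v)\le0$ where $w\ge B$. Moreover, $|\nabla w\cdot s|$ equals $1$ if $\gamma=1$, and it equals $c|u|\le\theta(|u|+g)^2$ if $\gamma>1$. By the maximum principle, $v$ stays in $\Sigma_{2B}$ up to a time $T_0>0$ that depends only on $B$, $\gamma$ and $\|a\|_{L^\infty}$.

To exclude vacuum we estimate $y:=-\log\rho$ with the heat kernel, as in \cite{CHY}. The last term of \eqref{visc} lets us include $\gamma=1$. Since $|u|\le2B+y_+$, we have
\[
y_t-\eps y_{xx}\le u_x+\frac{u^2}{4\eps}+\|a\|_{L^\infty}|u|+\eps-\eps e^y\le u_x+C_\eps .
\]
Duhamel's formula gives, for $Y(t):=\max_xy_+$,
\[
Y(t)\le C_\eps+C_\eps\int_0^t(t-t')^{-1/2}\big(1+Y(t')\big)\,dt' .
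\]
Thus $Y$ stays bounded, and the solution exists on $[0,T_0]$.

\textbf{Step 3.} We let $\eps\to0$. For $(\eta,q)\in\PP$, convexity gives $\nabla\eta\cdot(v_*-v)\le\eta(v_*)-\eta(v)\le C$. Hence
\begin{equation}\label{viscent}
\eta_t+q_x+\eps\nabla^2\eta(v_x,v_x)\le\eps\eta_{xx}+a^\eps\nabla\eta\cdot s+C\eps .
\end{equation}
Integrating over a period yields $\eps\iint\nabla^2\eta(v_x,v_x)\le C$. For $\eta=\E$ this implies $\eps\iint\rho u_x^2\le C$. Multiplying the first equation of \eqref{visc} by $\rho$, we then find
\[
\eps\iint\rho_x^2\le C+\tfrac12\iint\rho^2|u_x|\le C\eps^{-1/2}.
\]
So $\eps\rho_x$ and $\eps\rho u_x$ tend to zero in $L^2$. If $\gamma>1$, then $|\eta_x|\le C(|\rho_x|+\rho|u_x|)$, and therefore $\eps\eta_x\to0$ in $L^2$. If $\gamma=1$, this argument covers $\eta_0=\rho$. For $k\neq0$ we have
\begin{equation}\label{hess}
\nabla^2\eta_k(v_x,v_x)=\eta_k\big(k^2y_x^2-2k(\nu_k-1)y_xu_x+k^2u_x^2\big),\qquad 0<\nu_k-1<|k| .
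\end{equation}
Thus $|\partial_x\eta_k|^2\le C\,\nabla^2\eta_k(v_x,v_x)$, and again $\eps\,\partial_x\eta_k\to0$ in $L^2$.

We have verified \eqref{murat}, so a subsequence converges a.e.\ by Theorem~\ref{cc}. Passing to the limit in \eqref{viscent} gives \eqref{ventropy}. The equations provide a weakly continuous representative, and we obtain a bounded solution on $[0,T_0]$.

\textbf{Step 4.} We continue the solution. Fix $T>0$. We may assume $M>0$. A bounded solution in $J$ is also one in $J':=(\ell-|J|,r+|J|)$. On $J$, the mass function of $J'$ lies between $M$ and $2M$. Since $U\ge-1$, the bound $E_*$ is controlled by the initial energy and by $\int_JA\,dx$.

Apply Proposition~\ref{key} in $J'$, with $x_0$ and $x_2$ its endpoints, $x_1=r$ and $\delta=M/2$. Apply also its mirror image. Every bounded solution with our data on $[0,T']$, $T'\le T$, then satisfies $(\rho,m)(t,\cdot)\in\Sigma_{C/t}$, with $C$ independent of $T'$. This holds for every $t>0$ by weak continuity. From time $T_0$ on, we can therefore restart Steps 1--3 with a fixed time step until we reach $T$. Since $T$ is arbitrary, the proof is complete.
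\end{proof}

\section{Passage to finite energy data}\label{sec3}

We now assume the hypotheses of Theorem~\ref{main}. Let $J_n=(\ell_n,r_n)$ increase to $\Omega$, with $\bar J_n$ compact in $\Omega$. Keep the initial data at those points of $J_n$ where $\bar\rho\le n$ and $|\bar u|\le n$, and replace them by vacuum elsewhere. The masses and energies of these data converge to $\bar M$ and $\bar E$. Let $(\rho^n,u^n)$ be the corresponding solutions from Proposition~\ref{exist}. From now on we restrict them to $J_n$ and extend them by vacuum to $\Omega$. We pass to subsequences without comment.

\subsection{Confinement of the mass}

\begin{lemma}\label{tight}
For every $T>0$ the following hold uniformly in $n$ and $t\le T$. The integral $\int_\Omega(\rho^n(u^n)^2+|U(\rho^n)|)A\,dx$ is bounded, and the measures $\rho^nA\,dx$ are tight in $\Omega$. If $\gamma=1$, then $\int_\Omega\rho^nVA\,dx$ is bounded and $\int_\Omega\rho^n(V-L)_+A\,dx\to0$ as $L\to\infty$.
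\end{lemma}

\begin{proof}
For Lipschitz $\chi\ge0$, the mass equation gives
\begin{equation}\label{mom}
\int_\Omega\rho^n(t)\chi A\,dx\le\int_\Omega\bar\rho\chi A\,dx+\int_0^t\!\int_\Omega\rho^n|u^n||\chi'|A\,dx\,dt' .
\end{equation}
If $\gamma>1$, the first claim is the energy inequality. If $\gamma=1$, we use
\begin{equation}\label{neg}
(\rho\log\rho)_-\le\rho V+e^{-V}.
\end{equation}
It shows that $\int(\rho^n(u^n)^2+|U(\rho^n)|)A\le C(1+\int\rho^nVA)$. By \eqref{mom} with $\chi=V$ and Gronwall's lemma, both sides are bounded. For $\chi=(V-L)_+$ the last term of \eqref{mom} is $O(L^{-1/2})$, because the mass in $\{V>L\}$ is $O(1/L)$. This proves the last claim.

Tightness at infinity follows from \eqref{mom} with $\chi=\min\{1,(|x|-L)_+/L\}$. If $I\subset\Omega$ is adjacent to a finite endpoint and $L>1$, then
\[
\int_I\rho^nA\,dx\le L\int_IA\,dx+C\sup_{\rho>L}\frac{\rho}{U(\rho)} .
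\]
By \eqref{geom}, this is small if we first take $L$ large and then $I$ short.
\end{proof}

Let $h^n$ be the mass function of $\rho^n$. Since $U$ is superlinear, $h^n$ is locally equicontinuous in $x$. Since $\partial_th^n=-m^nA$ is bounded in $L^\infty(0,T;L^1)$, mollification in $x$ shows that $h^n$ is also equicontinuous in $t$, as in \cite{LW}. Thus $h^n\to h$ locally uniformly in $[0,\infty)\times\Omega$. By tightness, $h$ tends to $0$ and to $\bar M$ at the two ends of $\Omega$, uniformly for bounded $t$. The open sets
\[
\OO_+:=\{t>0,\ h>0\},\qquad \OO_-:=\{t>0,\ h<\bar M\}
\]
cover $(0,\infty)\times\Omega$, and we put $\OO:=\OO_+\cap\OO_-$.

Fix $T$, $\delta$ and a compact set $K\subset\Omega$. By tightness there is $x_0\in\Omega$ to the left of $K$ with $h^n(t,x_0)\le\delta/4$ for all $n$ and all $t\le T$. For large $n$ we have $h^n\ge\delta/2$ at those points of $[0,T]\times K$ where $h\ge\delta$. Proposition~\ref{key} and its mirror image now give, in $(0,T)\times K$ and uniformly for large $n$,
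\begin{equation}\label{nbounds}
w^n\le C/t\quad\text{where }h\ge\delta,\qquad z^n\ge-C/t\quad\text{where }h\le\bar M-\delta .
\end{equation}

\subsection{Integrability of the energy flux}

At the edge of the gas only one of the bounds \eqref{nbounds} is available. This is enough to bound the energy flux from one side. Put $N:=1+|u|+|g(\rho)|$. For all states we have
\[
\rho+\rho u^2+P+|U|\le C\rho N^2,\qquad|\Q|\le C\rho N^3 .
\]

\begin{lemma}\label{oneside}
If $z\ge-B$, then, with $C$ depending only on $B$ and $\gamma$,
\[
\rho N^3\le C(1+\rho u_+^3),\qquad \rho u\ge-C,\qquad \Q\ge\tfrac14\rho|u|^3-C\min\{1,\sqrt\rho\}.
\]
\end{lemma}

\begin{proof}
The assumption reads $g(\rho)\le u+B$. If $u\le1$, then $\rho$ is bounded and $N\le C(1+|g|)$. Hence $\rho N^3\le C\sqrt\rho$, which gives all three claims.

Let $u>1$. If $g\ge-u$, then $N\le Cu$. Otherwise $\gamma=1$, $\rho<1$ and $\rho N^3\le C\rho|\log\rho|^3\le C$. This proves the first claim, and the second is trivial. The third is clear for $\gamma>1$. For $\gamma=1$ we have $\Q-\frac14\rho u^3\ge\rho u(\frac14u^2+\log\rho)$. This is negative only if $\rho<1$ and $u<2|\log\rho|^{1/2}$, and then it is at least $-C\sqrt\rho$.
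\end{proof}

Use \eqref{flux} with $\phi\ge0$ compactly supported in $\OO_-$. By \eqref{nbounds} and Lemma~\ref{oneside}, the integrals $\iint\phi\rho^n(N^n)^3$ are bounded. The mirror argument applies in $\OO_+$, so
\begin{equation}\label{cubic}
\rho^n(N^n)^3\quad\text{is bounded in }L^1_\loc\big((0,\infty)\times\Omega\big).
\end{equation}

\subsection{Strong convergence}

On each compact subset of $\OO$, the states $(\rho^n,m^n)$ lie in a fixed $\Sigma_B$ for large $n$, by \eqref{nbounds}. The inequalities \eqref{weak} give \eqref{murat} there, with $r^n=0$. By Theorem~\ref{cc} and a diagonal argument, $(\rho^n,m^n)$ converges a.e.\ in $\OO$.

If $h(t,x)=0$, the mass of $\rho^n(t,\cdot)$ to the left of $x$ tends to zero. If $h(t,x)=\bar M$, the same holds to the right of $x$. So $\rho^n\to0$ in $L^1_\loc$ outside $\OO$. We obtain a pair $(\rho,u)$ such that
\[
\rho^n\to\rho\ \text{ a.e.},\qquad u^n\to u\ \text{ a.e.\ in }\{\rho>0\}.
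\]
The bounds \eqref{nbounds} pass to the limit and give \eqref{bounds}. Fatou's lemma gives $\rho N^3\in L^1_\loc((0,\infty)\times\Omega)$.

For every $L\ge1$ we have
\[
\rho N^2\le L^{-1}\rho N^3+L^2\rho\,\mathbf 1_{\{N\le L\}},
\]
and $\rho$ is bounded on $\{N\le L\}$. By \eqref{cubic}, the sequence $\rho^n(N^n)^2$ is therefore locally equi-integrable for $t>0$, and it tends to zero in $L^1_\loc$ on $\{\rho=0\}$. Vitali's theorem yields the following statement.

\begin{lemma}\label{conv}
Let $H(\rho,u)$ be continuous for $\rho>0$ and zero in the vacuum. Suppose that $|H|\le C(\rho N^2+\sqrt\rho\,N)$ along the sequence, on a compact subset of $(0,\infty)\times\Omega$. Then $H(\rho^n,u^n)\to H(\rho,u)$ in $L^1$ on that set.
\end{lemma}

The lemma applies to all terms in \eqref{euler}. By Lemma~\ref{tight}, the time interval $(0,\tau)$ contributes only $O(\tau)$ to the weak formulation. So \eqref{euler} and the initial condition hold in the limit. By tightness, $\rho^nA\to\rho A$ and $m^nA\to mA$ in $L^1((0,T)\times\Omega)$. Consequently the mass is conserved, and $h$ is the mass function of $\rho$. The mass equation also holds for test functions that do not vanish at the finite endpoints of $\Omega$.

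Put $\E_V:=\E$ if $\gamma>1$, and $\E_V:=\E+\rho V+e^{-V}$ if $\gamma=1$. By \eqref{neg}, we have $\E_V\ge0$. For $\gamma=1$, Lemma~\ref{tight} gives $\int\rho^nVA\to\int\rho VA$ for a.e.\ $t$. Fatou's lemma, applied to $\E_V$, then shows that $\int\E A\le\bar E$ for a.e.\ $t$. The remaining bound in part~1 of Definition~\ref{def} follows from Lemma~\ref{tight} and Fatou's lemma.

We turn to the initial trace. Let $t\to0$ outside a null set. By the equations and the energy bound, $(\rho,m)(t)$ converges weakly in $L^1_\loc(\Omega)$ to the data. The energy bound, together with \eqref{mom} for $\chi=V$ when $\gamma=1$, gives
\[
\limsup_{t\to0}\int_\Omega\E_V(t)A\,dx\le\int_\Omega\E_V(0)A\,dx .
\]
The function $\E_V$ is nonnegative, lower semicontinuous and strictly convex in $(\rho,m)$. By Jensen's inequality, every Young measure generated by $(\rho,m)(t)$ is a Dirac mass. So $(\rho,m)(t)$ converges strongly in $L^1_\loc$. The pointwise lower limit of $\E_V(t)$ along a.e.\ convergent sequences is at least $\E_V(0)$, and the integrals converge. Hence $\E_V(t)A$ converges in $L^1$. This proves part~4 of Definition~\ref{def}.

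\subsection{The local energy inequality}

We do not claim that $\Q^n$ converges to $\Q$. Instead, we first pass to the limit in entropies of slower growth. We then approximate the energy by such entropies, for the limit solution alone.

\medskip\noindent\textbf{The case $\gamma>1$.}
Let $\psi\in C^2$ be convex and of at most quadratic growth, so that $|\psi'(s)|\le C(1+|s|)$. Fix a smooth, compactly supported cutoff $0\le\omega\le1$ that equals $1$ near $0$. Define convex weights $\psi_j$ by
\[
\psi_j''(s)=\omega(s/j)\,\psi''(s),\qquad \psi_j(0)=\psi(0),\qquad \psi_j'(0)=\psi'(0).
\]
Each $\psi_j'$ is bounded, and
\[
\rho\,\eta_{\psi,\rho}=\eta_\psi+\rho c\int\tau\,\psi'(u+g\tau)\,\mu(d\tau).
\]
So the functions $\eta$, $q$ and $\rho u\,\eta_{,\rho}$ associated with $\psi_j$ are bounded by $C_j\rho N^2$. By Lemma~\ref{conv}, the limit satisfies \eqref{entropy} for $\psi_j$. The same functions are bounded by $C\rho N^3$, uniformly in $j$. Dominated convergence gives \eqref{entropy} for $\psi$. The choice $\psi=s^2/2$ gives \eqref{lei}.

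\medskip\noindent\textbf{The case $\gamma=1$.}
We work on a compact subset of $\OO_-$, where $z^n\ge-B$ and $z\ge-B$ for some $B\ge0$. Let $k>0$. The mirror image of \eqref{exp2} gives $\eta_{-k}\le e^{kB}(\rho+\sqrt\rho)$. By \eqref{exp1} and Lemma~\ref{conv}, the limit satisfies \eqref{entropy} for $\eta_{-k}$. Adding multiples of the two equations \eqref{euler}, we obtain \eqref{entropy} for
\[
\hat\eta_k:=k^{-2}(\eta_{-k}-\rho+km).
\]
Write $\nu=\nu_k$ and $y:=(\nu-1)\log\rho-ku$. Using $\nu-1=k^2/\nu$, we compute
\[
\hat\eta_k=\rho\Big(\frac{e^y-1-y}{k^2}+\frac{\log\rho}\nu\Big),\qquad
\hat q_k=u\hat\eta_k+\rho\,\frac{\nu-e^y}{k\nu},\qquad
\rho\,\hat\eta_{k,\rho}=\hat\eta_k+\frac{\rho e^y}\nu .
\]
As $k\to0$ we have $y/k\to-u$. Hence $\hat\eta_k\to\E$ pointwise, and both $\hat q_k$ and $\rho u\,\hat\eta_{k,\rho}$ converge pointwise to $\Q$.

For $k\le1/4$ we have $|y|\le kN$. Since $\log\rho\le u+B$, we also have $y\le B+u_-/4$. All three quantities are thus bounded by $C\rho e^{u_-/4}N^3$. Where $u\ge0$, this is integrable. Where $u<0$, we have $e^{u_-}\le e^B/\rho$ and $\rho\le e^B$, so it is at most $C\rho^{3/4}(1+|\log\rho|)^3\le C$. Dominated convergence gives \eqref{lei} in $\OO_-$. The mirror argument applies in $\OO_+$, and a partition of unity gives \eqref{lei} in $(0,\infty)\times\Omega$.

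\medskip
This completes the proof of existence and of part (i) of Theorem~\ref{main}.

\subsection{The origin}

Let $\Omega=(0,\infty)$ and $A=x^\alpha$. Fix $T>0$. Choose $x_*\le1/2$ such that $h\le\bar M/2$ on $[0,T]\times(0,2x_*]$.

\begin{lemma}\label{origin}
For every nonnegative $\phi\in C_c^1(0,T)$ there is a constant $C$ such that, for all large $n$ and a.e.\ $x\in(\ell_n,x_*)$,
\[
A(x)\int\phi\,\big(|\E^n|+|\Q^n|\big)(t,x)\,dt\le C(1+|\log x|)^2 .
\]
\end{lemma}

\begin{proof}
We drop the index $n$. From \eqref{flux} we get
\begin{equation}\label{flux2}
A(x)\int\phi\,\Q(t,x)\,dt\le C\quad\text{for a.e.\ }x .
\end{equation}

\textbf{Step 1.} Let $\gamma>1$. We localize the cubic flux estimate of \cite{LPT,LW}. The convex weight $\psi(s)=s_-^2$ may be used in \eqref{weak}, by approximation in $C^1$. For this weight,
\[
\rho u\,\eta_{\psi,\rho}-q_\psi=\rho c\int_{\{\tau<-u/g\}}\tau\,(u^2-g^2\tau^2)\,\mu(d\tau).
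\]
The integrand is odd in $\tau$, so we may replace the domain by $\{\tau<-|u|/g\}$, where the integrand is nonnegative. As $A'\ge0$, it follows that $\partial_t(\eta_\psi A)+\partial_x(q_\psi A)\le0$.

Let $\omega\ge0$ be a cutoff equal to $1$ on $(0,x_*]$ and to $0$ on $[2x_*,\infty)$. Test the inequality with $\phi(t)\,\omega(x')\mathbf 1_{\{x'>x\}}$. Using $0\le\eta_\psi\le2\E$, and \eqref{cubic} on the support of $\phi\omega'$, we get $-A(x)\int\phi\,q_\psi\,dt\le C$ for a.e.\ $x\in(\ell_n,x_*)$.

With $s=u+g\tau$, we have
\[
\Q-q_\psi=\frac\rho2\Big(u\int s|s|\,d\mu+\theta g\int\tau s|s|\,d\mu\Big).
\]
Both terms in the bracket are nonnegative, because $s|s|$ is odd and increasing and $\mu$ is even. Their sum is continuous and homogeneous of degree three in $(u,g)$, and it is positive unless $u=g=0$. So $\rho(|u|+g)^3\le C(\Q-q_\psi)$. Adding \eqref{flux2}, we find $A\int\phi\rho(|u|+g)^3\,dt\le C$. This suffices, because $\E+|\Q|\le C(1+\rho(|u|+g)^3)$ and $A\le1$.

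\textbf{Step 2.} Let $\gamma=1$ and $\varrho:=\rho A$. By \eqref{nbounds}, we have $-z\le C_2/t$ for $x\in[x_*,2x_*]$. We apply the mirror image of Lemma~\ref{comp} on $(0,T)\times(\ell_n,2x_*)$. There $-z$ replaces $w$, and $u-1$ replaces $u+c$. For $0<\eps<1$ take the Lipschitz barrier
\[
W:=\frac\Xi{t+\eps}-\log A,\qquad \Xi:=2C_2+T+1+2(2x_*-x+\bar M-h),
\]
with $F:=W_t$. Note that $-\log A\ge0$. If $\eps$ is small, depending on $n$, then $S=\{\rho>0,\ -z\ge W\}$ meets neither $\{t\le\eps\}$ nor $\{x\ge x_*\}$, up to null sets.

In $S$ we have $\log\varrho-u\ge\Xi/(t+\eps)\ge1$. This implies both $\varrho-u\ge\Xi/(t+\eps)$ and $\varrho-u\ge|u|$. Since $a\ge0$, we obtain
\[
W_t+(u-1)W_x+au=a+\frac{2(1-u+\varrho)-\Xi/(t+\eps)}{t+\eps}\ge\frac{2+|u|}{T+1}.
\]
The lemma gives $u-\log\varrho\ge-C/t$, with $C$ independent of $n$.

On the support of $\phi$, Lemma~\ref{oneside} therefore applies to the state $(\varrho,u)$. It yields
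\begin{align*}
A\Q(\rho,u)=\Q(\varrho,u)+\varrho u|\log A|&\ge\tfrac14\varrho|u|^3-C(1+|\log x|),\\
A\big(|\E|+|\Q|\big)(\rho,u)&\le C(1+|\log x|)(1+\varrho|u|^3).
\end{align*}
The first line and \eqref{flux2} give $\int\phi\varrho|u|^3\,dt\le C(1+|\log x|)$. The second line then proves the claim.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{main}\,(ii)]
By Lemma~\ref{origin} and Fatou's lemma, $\Q A$ is locally integrable up to $x=0$ for $t>0$. Let $\phi\ge0$ belong to $C_c^1((0,T)\times[0,\infty))$. Put $\omega_\eps(x):=\omega(x/\eps)$, where $\omega$ is smooth and nonincreasing, equals $1$ near $0$, and vanishes on $[1,\infty)$. Let $\eps<x_*$.

For the approximate solutions, \eqref{lei} may be tested with $\phi\omega_\eps$, because the test function need not vanish at the wall $\ell_n$. By Lemma~\ref{origin}, this gives
\[
\iint\phi\,|\omega_\eps'|\,\Q^nA\,dx\,dt\le C\int_0^\eps(1+|\log x|)^2\,dx=:\kappa_\eps .
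\]
For fixed $\eps$, Lemma~\ref{oneside} gives $\Q^n\ge-C_\eps\min\{1,\sqrt{\rho^n}\}$ on the support of $\phi\omega_\eps'$. So Fatou's lemma applies, and the same inequality holds for $\Q$. Testing \eqref{lei} for the limit with $\phi(1-\omega_\eps)$, we obtain
\[
\iint(\E\phi_t+\Q\phi_x)(1-\omega_\eps)A\,dx\,dt\ge-\iint\phi\,|\omega_\eps'|\,\Q A\,dx\,dt\ge-\kappa_\eps .
\]
Letting $\eps\to0$ proves \eqref{lei} up to the origin.

We have already seen that the mass equation holds for test functions that need not vanish at $x=0$. The momentum equation extends to $C^1$ test functions with $\phi(t,0)=0$. Indeed, if we test with $\phi(1-\omega_\eps)$, the error is at most
\[
C\int_0^T\!\int_0^\eps\big(|m|+\rho u^2+P\big)A\,dx\,dt+C\int_0^\eps\bar\rho|\bar u|A\,dx,
\]
which tends to zero.

Finally, let $\alpha=d-1$. For a scalar test function $\Phi$ on $\R^d$, take $\phi(t,x)=\int_{S^{d-1}}\Phi(t,x\sigma)\,d\sigma$. For a vector test function, take $\phi(t,x)=\int_{S^{d-1}}\Phi(t,x\sigma)\cdot\sigma\,d\sigma$, which vanishes at $x=0$. These choices turn the radial statements into the equations and the energy inequality in $\R^d$; compare \cite{S}.
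\end{proof}

\end{document}
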